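\documentclass[10pt]{amsart}

\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\diver}{div}

\begin{document}

\title[Hypoelliptic log-derivative bounds]{Bounds on log-derivatives of the heat kernel for general H\"ormander operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pointwise bounds on logarithmic derivatives of heat kernels are known for elliptic operators, for symmetric sub-Laplacians, and for some special degenerate diffusions. We prove such bounds, of all orders, for every operator satisfying the parabolic H\"ormander condition, with arbitrary drift and on an arbitrary manifold. If the weighted step is $s$, then wherever $p_t\geq e^{-A/t}$, each derivative of $\log p_t$ costs at most $t^{-s}$, and each derivative along the noise costs at most $t^{-(1+1/2+\cdots+1/s)}$. For every even $s\geq 4$, the first exponent is optimal and the second is optimal up to an additive $\log 2$. Thus the Riemannian rate $1/t$ fails even along the noise, and the correct exponent is $\log s+O(1)$. As consequences, hypoelliptic bridges are semimartingales up to their terminal time, and the Riemannian bounds hold on incomplete manifolds with no condition on the drift or on the distance to infinity.
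\end{abstract}

\maketitle

\section{Introduction}

The heat kernel of a compact Riemannian manifold satisfies
\begin{equation}\label{Eqn:Classical}
\left|\nabla^N_x\log p_t(x,y)\right|\leq C_N\left[\frac{d(x,y)}{t}+\frac1{\sqrt t}\right]^N,\qquad t\in(0,1],
\end{equation}
by work of Sheu \cite{Sheu}, Hsu \cite{Hsu}, and Stroock--Turetsky \cite{ST}. Estimates of this kind control the drift of the Brownian bridge, and so they underlie much of the analysis on loop spaces. Chen--Li--Wu \cite{CLW} obtained \eqref{Eqn:Classical} locally uniformly on complete manifolds for $N\leq2$. Neel--Sacchelli \cite{NS} obtained it for all $N$ on incomplete manifolds, provided that the drift is conservative and that almost minimizing paths from $x$ to $y$ stay in a compact set.

In \cite{NS}, two obstacles to going further are identified: lack of symmetry and lack of ellipticity. The second has recently been overcome for symmetric operators. Baudoin--Yang \cite{BY} proved a Li--Yau inequality for symmetric sums of squares of any step, and with it the case $N=1$ of \eqref{Eqn:Classical} for the horizontal gradient on compact manifolds. Earlier results required further structure, such as step two \cite{CaoYau} or the absence of abnormal minimizers \cite{NS2}.

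In this paper we give up symmetry and ellipticity together. We consider a general H\"ormander operator
\[
L=\frac12\sum_{i=1}^mX_i^2+X_0+c
\]
with smooth real coefficients on a manifold $M$, where brackets with the drift $X_0$ may be needed to span the tangent space. The tools of the symmetric theory are then unavailable. There need be no finite control distance, no Gaussian lower bound, and no parabolic Harnack inequality on cylinders. The heat kernel can decay exponentially on the diagonal \cite{BAL}, and it can vanish on open sets \cite{CMP}. Malliavin calculus bounds $\nabla^Np_t$ in absolute terms and $\nabla^Np_t/p_t$ on average \cite{KS2,KS3}, and there are entropy-gradient estimates for stochastic Hamiltonian systems and related equations \cite{GW,WZ}. We know of no pointwise analogue of \eqref{Eqn:Classical} for the whole class.

To state one, we give the letters $1,\dots,m$ weight $1$ and the letter $0$ weight $2$. For a word $I=(i_1,\dots,i_k)$ with $i_k\neq0$, let $|I|$ be the sum of the weights of its letters, and let
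\[
X_I=[X_{i_1},[X_{i_2},\dots,[X_{i_{k-1}},X_{i_k}]\dots]].
\]
A vector field has \emph{weight at most $w$} if it is a linear combination, with smooth coefficients, of the $X_I$ with $|I|\leq w$. We say that $L$ has \emph{step $s$} if the $X_I$ with $|I|\leq s$ span every tangent space, in which case every vector field has weight at most $s$. The parabolic H\"ormander condition says exactly that, locally, $L$ has step $s$ for some $s$.

Following Hamilton \cite{Hamilton} and Souplet--Zhang \cite{SZ}, we replace $1+d^2/t$ by a parameter $H\geq 1$ measuring how small the solution is. Let $h_j=1+\frac12+\dots+\frac1j$, and set
\begin{equation}\label{Eqn:Lambda}
\Lambda=\sqrt{\frac Ht}+H,\qquad \Lambda_w=\Lambda\,H^{h_s-h_w}\quad(1\leq w\leq s).
\end{equation}

\begin{theorem}\label{THM:Main}
Let $L$ have step $s$, let $K$ be a compact subset of an open set $U\subset M$, and let $Z_1,\dots,Z_N$ be vector fields of weights at most $w_1,\dots,w_N\in\{1,\dots,s\}$. There is a constant $C$ with the following property. If $t\in(0,1]$ and $u$ is a smooth solution of $\partial_tu=Lu$ on $[t/2,t]\times U$ with $0\leq u\leq1$, then
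\begin{equation}\label{Eqn:Linear}
|Z_1\cdots Z_Nu(t,x)|\leq C\,\Lambda_{w_1}^{w_1}\cdots\Lambda_{w_N}^{w_N}\left(u(t,x)+e^{-H}\right)
\end{equation}
for all $x\in K$ and $H\geq1$. If $u(t,x)>0$, then with $H=\log(e/u(t,x))$,
\begin{equation}\label{Eqn:Log}
|Z_1\cdots Z_N\log u(t,x)|+\frac{|Z_1\cdots Z_Nu(t,x)|}{u(t,x)}\leq C\,\Lambda_{w_1}^{w_1}\cdots\Lambda_{w_N}^{w_N}.
\end{equation}
\end{theorem}

When $c$ is bounded above, let $p_t(x,y)$ be the minimal heat kernel of $L$ with respect to a smooth volume. We fix an auxiliary Riemannian metric to define $\nabla$ and $d$.

\begin{corollary}\label{Cor:Kernel}
Let $L$ have step $s$, with $c$ bounded above, and let $K\subset M$ be compact. For $t\in(0,1]$ and $x,y\in K$ with $p_t(x,y)>0$, the heat kernel satisfies \eqref{Eqn:Log} in either spatial variable, with
\[
H=1+\log\frac1t+\log^+\frac1{p_t(x,y)}.
\]
In particular, for any $A>0$, wherever $p_t(x,y)\geq e^{-A/t}$ we have
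\begin{equation}\label{Eqn:Rates}
|\nabla^N\log p_t(x,y)|\leq Ct^{-sN}\quad\text{and}\quad|X_{i_1}\cdots X_{i_N}\log p_t(x,y)|\leq Ct^{-h_sN}\qquad(1\leq i_j\leq m).
\end{equation}
\end{corollary}

For $s=1$ both rates are the $t^{-N}$ of \eqref{Eqn:Classical}. One might expect that derivatives along the noise always cost $1/t$, and that the harmonic number is an artifact of the proof. Our second theorem shows otherwise.

\begin{theorem}\label{THM:Sharp}
Let $m\geq1$ and $s=2m+2$, and consider the step $s$ operator
\[
L=\frac12\sum_{i=1}^m\partial_{x_i}^2+x_1^2x_2^2\cdots x_m^2\,\partial_z\quad\text{on }\bR^{m+1}.
\]
There are $A,\eps>0$ and a compact set $K$ such that the following hold.
\begin{enumerate}[(i)]
\item Whenever $A\leq H\leq1/t$, there are a solution $0\leq u\leq1$ on $(0,\infty)\times\bR^{m+1}$ and a point $q\in K$ such that, at $(t,q)$,
\[
u\geq e^{-AH},\qquad|\partial_z^Nu|=\left(\frac Ht\right)^{sN/2}u\ \text{ for all }N,\qquad\max_i|\partial_{x_i}\log u|\geq\eps\sqrt{\frac Ht}\,H^{h_{s/2}-1}.
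\]
\item For each $N$ and all small $t$, each of the inequalities
\[
|\partial_z^Np_t(q,q')|\geq\tfrac12t^{-sN}p_t(q,q'),\qquad\max_i|\partial_{x_i}\log p_t(q,q')|\geq\eps t^{-h_{s/2}}
\]
holds at some $(q,q')\in K\times K$ with $p_t(q,q')\geq e^{-A/t}$. Here the derivatives act on $q$.
\end{enumerate}
\end{theorem}

So for every even $s\geq4$, the bound $\Lambda^{sN}$ on unrestricted derivatives is attained, in both $t$ and $H$. The exponent along the noise can be lowered by at most $h_s-h_{s/2}<\log2$.

We give three applications. The first removes the hypotheses of conservativity and of distance to infinity from the main theorem of \cite{NS}.

\begin{corollary}\label{Cor:Riem}
Let $M$ be a connected, possibly incomplete, Riemannian manifold, and let $L=\Delta_{LB}+Z+c$, where $Z$ is any smooth vector field and $c$ is smooth and bounded above. Then \eqref{Eqn:Classical} holds for all $N$, in either variable, uniformly on every compact subset of $M\times M$.
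\end{corollary}

The second is a Harnack inequality at equal times which needs no controllability, together with a rate at which solutions vanish at the edge of their support.

\begin{corollary}\label{Cor:Harnack}
In the setting of Theorem \ref{THM:Main}, there is $\eps>0$, independent of $u$ and $t$, such that the following hold for distinct $x,x'\in K$.
\begin{enumerate}[(i)]
\item If $u(t,x)>0$, $H=\log(e/u(t,x))$, and $d(x,x')\leq\eps\Lambda^{-s}$, then $\frac12\leq u(t,x')/u(t,x)\leq2$.
\item If $s\geq2$ and $u(t,x')=0$, then $u(t,x)\leq\exp\big(1-\eps\,(t^{s/2}/d(x,x'))^{1/(s-1)}\big)$.
\end{enumerate}
\end{corollary}

The third concerns bridges. X.-M. Li \cite{Li} proved that they are semimartingales on the closed time interval for a class of step-two diffusions on compact manifolds, and suggested that this should hold much more generally. The question is raised again in \cite{NS}. (Entropy bounds offer another route to the integrability of bridge drifts; see \cite{Bridges}.)

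\begin{corollary}\label{Cor:Bridge}
Let $c=0$, let $L$ satisfy the parabolic H\"ormander condition, and suppose $p_T(x,y)>0$. Then the bridge $\xi_t$ from $x$ to $y$ is a continuous semimartingale on $[0,T]$. If $L$ has step $s$ near $y$, then almost surely, for $1\leq i\leq m$,
\[
X_i\log p_{T-t}(\cdot,y)(\xi_t)=O\left((T-t)^{-1/2}\left(\log\tfrac1{T-t}\right)^{h_s-1/2}\right)\quad\text{as }t\nearrow T.
\]
\end{corollary}

The idea of the proof is as follows. We may discard events of probability $e^{-H}$. Outside such an event, a fixed fraction of $CH$ independent time intervals of length $\rho^2$ carry noise that is uniformly non-degenerate. On any one of these intervals, a derivative of weight $w$ can be integrated by parts at cost $\rho^{-w}$. Meanwhile the path may travel a distance $H\rho$, which turns the derivative into $H\rho$ times one of weight $w+1$. We remove that one later, on a longer time scale. Balancing the two costs gives $\Lambda_w^w=(H/\Lambda_w)\Lambda_{w+1}^{w+1}$, and this recursion produces the harmonic numbers.

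Several ingredients are borrowed. The transport of brackets along the flow is standard in Malliavin calculus, and our use of it follows \cite{KS3,Kusuoka}. Integrating by parts in a positive fraction of many independent steps is familiar from the regularization of Markov chains \cite{BallyRey,Rey}. What we add is the hierarchy of scales tied to $H$, arranged so that the integration by parts weights are bounded outside an event of probability $e^{-H}$.

Section \ref{Sect:Background} recalls the classical results we use. In Section \ref{Sect:Removing} we prove the main estimate for periodic vector fields, and in Section \ref{Sect:Proofs} we localize it and derive the corollaries. Theorem \ref{THM:Sharp} is proved in Section \ref{Sect:Sharp}, and Section \ref{Sect:Remarks} describes what remains open.

\section{Hypoelliptic background}\label{Sect:Background}

Under the parabolic H\"ormander condition, H\"ormander's theorem \cite{Hormander} has the following standard consequences. Distributional solutions of $\partial_tu=Lu$ are smooth. The minimal heat kernel, which is the density of the Feynman--Kac semigroup of the diffusion killed at explosion, is smooth on $(0,\infty)\times M\times M$. It solves $\partial_tp=L_xp=L_y^*p$, and off the diagonal its extension by zero to $t\leq0$ is smooth.

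For the rest of this section and all of the next, we work in the \emph{periodic setting}: $M=\bR^n$, $c=0$, the $X_i$ are periodic under a lattice, and $L$ has step $s$. Every periodic vector field is then a combination of the $X_I$, $|I|\leq s$, with smooth periodic coefficients. Let $B$ be a Brownian motion in $\bR^m$, put $B^0_t=t$, and let $\Phi_t$ be the stochastic flow of diffeomorphisms
\[
d\Phi_t(x)=\sum_{i=0}^mX_i(\Phi_t(x))\circ dB^i_t,\qquad\Phi_0(x)=x.
\]
The semigroup $P_tf(x)=\E f(\Phi_t(x))$ preserves $C_b^\infty$. We use two estimates of Kusuoka and Stroock. First, by \cite{KS3,Kusuoka}, for any words $I_1,\dots,I_k$,
\begin{equation}\label{Eqn:KSGrad}
\|X_{I_1}\cdots X_{I_k}P_tf\|_\infty\leq Ct^{-(|I_1|+\dots+|I_k|)/2}\|f\|_\infty,\qquad t\in(0,1],\ f\in C_c^\infty.
\end{equation}
Second, by \cite[Section 3]{KS2}, for any multi-indices $\alpha,\beta$ and any bounded set, there are $C,\nu,\eps>0$ such that
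\begin{equation}\label{Eqn:KSKernel}
|\partial_x^\alpha\partial_y^\beta p_t(x,y)|\leq Ct^{-\nu}e^{-2\eps|x-y|^2/t}
\end{equation}
for $t\in(0,1]$ and $x,y$ in that set.

We also use two facts about flows, for which see \cite{Kunita}. The first concerns an SDE with $C_b^\infty$ coefficients, coupled to linear SDEs whose coefficients are $C_b^\infty$ functions of its solution, all depending smoothly on finitely many bounded parameters. The solution is smooth in the starting point and the parameters. On $[0,1]$, all moments of all its derivatives are bounded in terms of the bounds on the coefficients.

For the second, given a differential operator $D$, define $\Phi_t^*D$ by $(\Phi_t^*D)(f\circ\Phi_t)=(Df)\circ\Phi_t$. Then
\begin{equation}\label{Eqn:Ito}
d(\Phi_t^*D)=\sum_{i=0}^m\Phi_t^*[X_i,D]\circ dB^i_t.
\end{equation}
This is usually stated for vector fields. In general, the coefficients of $\Phi_t^*D$ at $x$ are smooth functions of a finite jet of $\Phi_t$ at $x$, so the Stratonovich chain rule reduces \eqref{Eqn:Ito} to the same identity for ordinary flows.

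\section{Removing derivatives one weight at a time}\label{Sect:Removing}

Fix $N$. In this section $H$ and $\Lambda$ are free parameters with $\Lambda\geq H\geq1$, and constants do not depend on them. We call a smooth periodic function \emph{tame} if it and each of its derivatives are bounded independently of these parameters. For $1\leq w\leq s$, put
\[
\Lambda_w=\Lambda H^{h_s-h_w},\qquad a_w=\Lambda_w^w,\qquad\ell_w=H/\Lambda_w,
\]
and let $a_w=a_s$ for $w>s$. Then $\Lambda_1\geq\dots\geq\Lambda_s=\Lambda$ and $\ell_1\leq\dots\leq\ell_s\leq1$. For $w<s$ we have $\Lambda_w^{w+1}=Ha_{w+1}$, that is, $a_w=\ell_wa_{w+1}$. It follows that
\begin{equation}\label{Eqn:Scales}
1\leq a_1\leq a_2\leq\cdots,\qquad a_{v+1}\leq a_v/\ell_w\ \text{ for }v\geq w,\qquad a_{v+v'}\leq a_va_{v'}.
\end{equation}

The \emph{fields of level $v$} are the $X_I/a_v$ with $|I|=v$ if $v<s$, and the $X_I/a_s$ with $|I|\leq s$ if $v=s$. They map tame functions to tame functions. Let $\cY_w$ be the family of fields of level at least $w$. Let $D_w$ be the column vector of all products of at most $N$ members of $\cY_w$, including the empty product. Thus $D_{s+1}f=f$.

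\begin{lemma}\label{Lem:Algebra}
Let $1\leq w\leq s$.
\begin{enumerate}[(i)]
\item For $0\leq i\leq m$ there is a tame matrix $b_i$ such that $[X_i,D_w]=\ell_w^{-|i|}b_iD_w$.
\item Each entry of $D_w$ is a tame combination of operators $Y_1\cdots Y_jD'$, where $0\leq j\leq N$, the fields $Y_1,\dots,Y_j$ have level $w$, and $D'$ is an entry of $D_{w+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y=X_I/a_v$ and $Y'=X_J/a_{v'}$ belong to $\cY_w$. The field $[X_i,X_I]/a_{v+|i|}$ has level $v+|i|$ if $v+|i|<s$, and otherwise it is a tame combination of fields of level $s$. By \eqref{Eqn:Scales}, $\ell_w^{|i|}[X_i,Y]$ is therefore a tame combination of $\cY_w$. The Leibniz rule gives (i).

By the Jacobi identity, $[X_I,X_J]$ is a linear combination of brackets of weight $|I|+|J|$. So in the same way $[X_I,X_J]/a_{v+v'}$ is a tame combination of $\cY_w$, and by \eqref{Eqn:Scales} so is $[Y,Y']$. Exchanging adjacent factors in a product thus changes it by a tame combination of shorter products, and (ii) follows by induction on the length.
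\end{proof}

Part (i) shows that the flow distorts $D_w$ by a bounded amount until it has moved a distance $\ell_w$.

\begin{lemma}\label{Lem:Transport}
For $1\leq w\leq s$ there are random matrices $A_t(x)$ such that, almost surely, for all $x$ and all smooth $f$,
\[
D_w(f\circ\Phi_t)(x)=A_t(x)\,(D_wf)(\Phi_t(x)).
\]
They satisfy $\|A_t(x)\|_{L^\lambda}\leq C\exp(C\lambda t/\ell_w^2)$ for all $\lambda\geq2$.
\end{lemma}

\begin{proof}
Let $A_0$ be the identity and
\begin{equation}\label{Eqn:A}
dA_t=-\sum_{i=0}^m\ell_w^{-|i|}A_t\,b_i(\Phi_t)\circ dB^i_t.
\end{equation}
By \eqref{Eqn:Ito} and Lemma \ref{Lem:Algebra}, $d(A_t\Phi_t^*D_w)=0$. Hence $D_w=A_t\Phi_t^*D_w$, and we apply this to $f\circ\Phi_t$. In It\^o form, \eqref{Eqn:A} has diffusion coefficient at most $C|A_t|/\ell_w$ and drift at most $C|A_t|/\ell_w^2$, since $\ell_w\leq1$. So $\frac d{dt}\E|A_t|^\lambda\leq C\lambda^2\ell_w^{-2}\,\E|A_t|^\lambda$, which gives the moment bound.
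\end{proof}

Next we integrate by parts on one time interval of length $\Lambda_w^{-2}$, which we call a block. It is important that the cutoff $\chi$ below depends only on the noise in the block, and not on the position of the diffusion.

\begin{lemma}\label{Lem:Block}
There are $\rho_0,\delta\in(0,1)$, an integer $l$, and $\vartheta\in C_c^\infty(\bR^l;[0,1])$, all independent of $H$ and $\Lambda$, with the following property. Let $1\leq w\leq s$ and suppose $\rho=1/\Lambda_w\leq\rho_0$. Then $\phi=\Phi_{\rho^2}$ can be realized as a function of a random pair $(W,\eta)$, with $\eta\in\bR^l$, and there is a set $\cE$ such that:
\begin{enumerate}[(i)]
\item $\chi=\one_{\cE}(W)\vartheta(\eta)$ has mean at least $\delta$;
\item if $W\in\cE$, $z\in\bR^n$, $F$ is smooth, and $\theta$ is smooth and supported in $\operatorname{supp}\vartheta$, then
\[
\big|\E_\eta\left[\theta(\eta)\,D_w(F\circ\phi)(z)\right]\big|\leq C\|\theta\|_{C^N}\,\E_\eta\big[|D_{w+1}F|(\phi(z))\big],
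\]
where $\E_\eta$ denotes conditional expectation given $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be a Brownian motion in $\bR^m$ on $[0,1]$, with $W^0_t=t$. Let $e_1,e_2,\dots$ be an orthonormal basis of $L^2([0,1];\bR^m)$ consisting of smooth functions. For $\eta\in\bR^l$, which for now is deterministic, put $W^\eta_t=W_t+\sum_{a\leq l}\eta_a\int_0^te_a$. Let $\phi_t$ be the flow of the fields $\rho^{|i|}X_i$ driven by $W^\eta$, and let $\phi=\phi_1$. As in Lemma \ref{Lem:Transport},
\begin{equation}\label{Eqn:BlockA}
D_w(F\circ\phi)=A\,(D_wF)\circ\phi,
\end{equation}
where $A$ is the value at time $1$ of the solution of \eqref{Eqn:A} with $\Phi$, $B$, and $\ell_w^{-1}$ replaced by $\phi$, $W^\eta$, and $\rho/\ell_w=1/H\leq1$.

We first compute the derivative of $\phi$ in $\eta$. Let $T$ be the column of fields $T_I=\rho^{|I|}X_I$, $|I|\leq s$. The bracket $[\rho^{|i|}X_i,T_I]$ equals $T_{iI}$ if $|iI|\leq s$, and otherwise it is $\rho$ times a tame combination of the $T_J$. Thus $[\rho^{|i|}X_i,T]=(S_i+\rho R_i)T$, where $R_i$ is tame and $(S_i)_{IJ}$ is $1$ if $J=iI$ and $0$ otherwise. For $\kappa\in[0,1]$, let $G_0$ be the identity and define
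\[
dG_t=\sum_{i=0}^m\big(S_i+\kappa R_i(\phi_t)\big)G_t\circ dW^{\eta,i}_t,\qquad\Gamma_{aJ}=\sum_{i=1}^m\int_0^1e_a^i(t)\,(G_t)_{(i),J}\,dt\quad(a\leq l).
\]
When $\kappa=\rho$, \eqref{Eqn:Ito} gives $\phi_t^*T=G_tT$. By variation of constants,
\[
\partial_{\eta_a}\phi(z)=d\phi(z)\sum_{i=1}^m\int_0^1e_a^i(t)\,(\phi_t^*T_{(i)})(z)\,dt.
\]
Hence, for $\kappa=\rho$ and any smooth $g$,
\begin{equation}\label{Eqn:Variation}
\partial_\eta(g\circ\phi)=\Gamma G_1^{-1}\,(Tg)\circ\phi.
\end{equation}

We now show that $\Gamma$ has a bounded left inverse with positive probability. Let $\Gamma^0$ be its value at $\kappa=0$, $\eta=0$, which depends only on $W$. For an arbitrary word $J=(j_1,\dots,j_k)$, let $W^J_t$ be the iterated Stratonovich integral of $dW^{j_1}\cdots dW^{j_k}$ over $0<t_1<\dots<t_k<t$, with $W^\emptyset=1$. Solving the triangular system for $G$ gives
\[
\Gamma^0_{a,Ji}=\int_0^1e_a^i(t)\,W^J_t\,dt .
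\]
Almost surely, the functions $t\mapsto W_t^J$ are linearly independent. To see this, fix a path for which the quadratic covariations along dyadic partitions take their usual values, $\langle W^{Jj},W^i\rangle_t=\delta_{ij}\int_0^tW^J_r\,dr$ for $i\geq1$. Suppose $\sum_J\lambda_JW^J\equiv0$, and argue by induction on the maximal length of the words. Taking the covariation with $W^i$ gives $\sum_J\lambda_{Ji}W^J\equiv0$, so $\lambda_{Ji}=0$ for $i\geq1$. Differentiating what remains in $t$ gives $\lambda_{J0}=0$, and then $\lambda_\emptyset=0$. Consequently we can fix $l$ and $\sigma>0$ such that, with probability at least $3/4$, $|\Gamma^0v|\geq2\sigma|v|$ for all $v$.

Let $\zeta_a=\int_0^1e_a\cdot dW$ for $a\leq l$. Consider $|\zeta|$ and the $C^{N+1}$ norms of $\phi(z)-z$, $A$, $G_1$, and $\Gamma$ as functions of $(z,\eta,\kappa)\in\bR^n\times\{|\eta|\leq1\}\times[0,1]$. These functions are periodic in $z$ and are built from equations with tame coefficients. By the moment bounds recalled in Section \ref{Sect:Background} and Sobolev embedding, there is a constant $C_1$ such that all these quantities are at most $C_1$ with probability at least $3/4$. Let $\cE$ be the intersection of this event with the preceding one, so that $\Prob(\cE)\geq1/2$. Choose $\rho_0$ to be a small multiple of $\sigma/C_1$. On $\cE$, for $|\eta|\leq\rho_0$ and $\kappa=\rho\leq\rho_0$, we then have $|\Gamma v|\geq\sigma|v|$ at every $z$. So \eqref{Eqn:Variation} gives
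\begin{equation}\label{Eqn:Inverse}
(Tg)\circ\phi=G_1(\Gamma^{\mathsf T}\Gamma)^{-1}\Gamma^{\mathsf T}\,\partial_\eta(g\circ\phi),
\end{equation}
and the matrix on the right is bounded in $C^N$ as a function of $\eta$.

Finally, we make $\eta$ random. Let $\zeta'$ be a standard Gaussian vector in $\bR^l$, independent of $W$, and set $\eta=\zeta'-\zeta$. Then $W^\eta$ is a Brownian motion, since it is $W$ with its first $l$ Gaussian coordinates resampled. For each fixed $\eta$, the flow $\phi$ agrees almost surely with the It\^o map evaluated at $W^\eta$. This remains true for our random $\eta$ by Fubini's theorem, because $\eta$ has the conditional density $(2\pi)^{-l/2}e^{-|\eta+\zeta|^2/2}$ given $W$. By Brownian scaling, $\phi$ is a realization of $\Phi_{\rho^2}$.

On $\cE$ and for $|\eta|\leq1$, this conditional density is bounded below and has bounded derivatives. So (i) holds for any fixed non-zero $\vartheta$ supported in $\{|\eta|<\rho_0\}$. For (ii), \eqref{Eqn:BlockA} and Lemma \ref{Lem:Algebra}(ii) reduce us to terms
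\[
\E_\eta\big[\theta(\eta)\,b(\eta)\,(Y_1\cdots Y_jD'F)(\phi(z))\big],\qquad\|b\|_{C^N}\leq C,
\]
with $Y_1,\dots,Y_j$ of level $w$ and $D'$ an entry of $D_{w+1}$. A field of level $w$ is $\rho^wX_I$ with $|I|\leq w$, so it is $T_I$ times a constant in $(0,1]$. Use \eqref{Eqn:Inverse} to replace $Y_1$ by a derivative in $\eta$, and integrate by parts. Doing the same for $Y_2,\dots,Y_j$ leaves $(D'F)(\phi(z))$ multiplied by a weight bounded by $C\|\theta\|_{C^N}$.
\end{proof}

Averaging over a number of blocks proportional to $H$ now removes the fields of level $w$, up to an exponentially small error.

\begin{lemma}\label{Lem:Window}
Let $\Lambda\geq1/\rho_0$, let $k=\lceil4H/\delta^2\rceil$, and put $\tau_w=k/\Lambda_w^2$. For $1\leq w\leq s$ and $f\in C_b^\infty$,
\[
|D_wP_{\tau_w}f|\leq C\,P_{\tau_w}|D_{w+1}f|+Ce^{-H}\|D_wf\|_\infty.
\]
\end{lemma}

\begin{proof}
Take $k$ independent copies $(W_j,\eta_j)$ of the pair in Lemma \ref{Lem:Block}, with flows $\phi^{(j)}$ and cutoffs $\chi_j$. Then $\Phi=\phi^{(k)}\circ\dots\circ\phi^{(1)}$ is a realization of $\Phi_{\tau_w}$. Let $\bar\chi=\frac1k\sum_j\chi_j$. Fix a smooth $g$ on $[0,1]$ with $0\leq rg(r)\leq1$, and with $rg(r)=1$ for $r\geq\delta/2$. Define
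\[
\theta_j=\tfrac1k\chi_j\,g(\bar\chi)\quad(1\leq j\leq k),\qquad\theta_0=1-\bar\chi g(\bar\chi).
\]
These sum to $1$, so
\begin{equation}\label{Eqn:Partition}
D_wP_{\tau_w}f(x)=\sum_{j=0}^k\E\big[\theta_j\,D_w(f\circ\Phi)(x)\big].
\end{equation}
Note that $\tau_w/\ell_w^2=k/H^2\leq C/H$. For times up to $\tau_w$, the matrices of Lemma \ref{Lem:Transport} for $D_w$ are therefore bounded in $L^{4H}$. The same holds for $D_{w+1}$, since $\ell_{w+1}\geq\ell_w$ if $w<s$, while for $w=s$ the matrix is $1$.

By Hoeffding's inequality, $\Prob(\theta_0\neq0)\leq e^{-k\delta^2/2}\leq e^{-2H}$. By Lemma \ref{Lem:Transport} and the Cauchy--Schwarz inequality, the term $j=0$ in \eqref{Eqn:Partition} is at most $Ce^{-H}\|D_wf\|_\infty$.

For $j\geq1$, write $\Phi=\Phi^+\circ\phi^{(j)}\circ\Phi^-$, and put $z=\Phi^-(x)$ and $F=f\circ\Phi^+$. Let $A^-$ be the matrix of Lemma \ref{Lem:Transport} for $D_w$ and $\Phi^-$ at $x$. Let $A^+$ be the one for $D_{w+1}$ and $\Phi^+$ at $\phi^{(j)}(z)$. Then
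\[
D_w(f\circ\Phi)(x)=A^-D_w(F\circ\phi^{(j)})(z),\qquad(D_{w+1}F)(\phi^{(j)}(z))=A^+(D_{w+1}f)(\Phi(x)).
\]
None of $A^-$, $z$, and $F$ depends on the $j$th block. The weight $\theta_j$ vanishes unless $W_j\in\cE$. As a function of $\eta_j$ it is supported in $\operatorname{supp}\vartheta$ and has $C^N$ norm at most $C/k$. Conditioning on everything except $\eta_j$ and applying Lemma \ref{Lem:Block}, we get
\[
\big|\E[\theta_j\,D_w(f\circ\Phi)(x)]\big|\leq\frac Ck\,\E\big[\Theta\,|D_{w+1}f|(\Phi(x))\big],\qquad\Theta=|A^-||A^+|.
\]
Since $\Phi^+$ is independent of $\phi^{(j)}(z)$, both factors of $\Theta$ are bounded in $L^{4H}$, and so $\|\Theta\|_{L^{2H}}\leq C_2$. Hence
\[
\E[\Theta\,;\,\Theta>eC_2]\leq(eC_2)^{1-2H}\,\E\Theta^{2H}\leq eC_2\,e^{-2H}.
\]
Splitting according to whether $\Theta\leq eC_2$, we bound the $j$th term of \eqref{Eqn:Partition} by
\[
\frac Ck\left(P_{\tau_w}|D_{w+1}f|(x)+e^{-2H}\|D_{w+1}f\|_\infty\right).
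\]
It remains to sum over $j$ and to note that $|D_{w+1}f|\leq|D_wf|$.
\end{proof}

\begin{lemma}\label{Lem:Periodic}
There is a constant $C_0\geq 1$ such that, if $H\geq1$, $0<t\leq1/H$, and $\Lambda=C_0\sqrt{H/t}$, then
\[
|D_1P_tf|\leq C\left(P_t|f|+e^{-H}\|f\|_\infty\right)\qquad\text{for all }f\in C_c^\infty.
\]
\end{lemma}

\begin{proof}
Take $C_0=\max(1/\rho_0,\sqrt{10s}/\delta)$. Then $\Lambda\geq C_0H$, so Lemma \ref{Lem:Window} applies, and $\tau_1+\dots+\tau_s\leq5sH/(\delta\Lambda)^2\leq t/2$. Put $t_w=t-\tau_1-\dots-\tau_{w-1}\in[t/2,t]$ for $1\leq w\leq s+1$. Since $a_v\geq t^{-v/2}$, the bound \eqref{Eqn:KSGrad} gives $\|D_1P_{t_w}f\|_\infty\leq C\|f\|_\infty$. Lemma \ref{Lem:Window}, applied to $P_{t_{w+1}}f$, then yields
\[
|D_wP_{t_w}f|\leq C\,P_{\tau_w}|D_{w+1}P_{t_{w+1}}f|+Ce^{-H}\|f\|_\infty.
\]
Combine these inequalities for $w=1,\dots,s$, and use $|D_{s+1}P_{t_{s+1}}f|\leq P_{t_{s+1}}|f|$.
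\end{proof}

\section{Proving the heat kernel bounds}\label{Sect:Proofs}

We return to an arbitrary manifold, and $\Lambda$ is again given by \eqref{Eqn:Lambda}. Lemma \ref{Lem:Periodic} uses only a time of order $1/H$. In that time the diffusion leaves a coordinate ball with probability at most about $e^{-H}$, which is why no global hypothesis is needed.

\begin{proof}[Proof of Theorem \ref{THM:Main}]
We first remove the potential. On $M\times(-1,1)$, with last coordinate $z$, the function $e^{z-1}u$ takes values in $[0,1]$ and solves the heat equation for
\[
\frac12\sum_{i=1}^mX_i^2+\frac12\partial_z^2+X_0+\left(c-\frac12\right)\partial_z.
\]
The brackets of the new system differ from the corresponding $X_I$ by multiples of $\partial_z$, which has weight $1$. So the new operator has step $s$, and each $Z_j$ still has weight at most $w_j$. We may thus assume $c=0$.

By compactness, it suffices to treat $x$ in the unit ball $O_1$ of a coordinate chart, where $O_r$ denotes the ball of radius $r$ and $\overline{O_5}$ is a compact subset of $U$. Multiply the $X_i$ by a cutoff supported in $O_5$ and equal to $1$ on $O_4$, and extend them periodically. Then add $n$ noise fields $\varphi_0\partial_1,\dots,\varphi_0\partial_n$, where $\varphi_0$ is periodic, vanishes on $O_3$, and equals $1$ outside the translates of $O_4$. The resulting operator is periodic, has step $s$, and agrees with $L$ on $O_3$. Let $P_t$ be its semigroup.

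Let $\varphi\in C_c^\infty(O_3;[0,1])$ equal $1$ on $O_2$. For $0<\tau\leq t/2$, put $f=\varphi\,u(t-\tau,\cdot)$. Duhamel's formula for $\varphi u$ gives, on $O_1$,
\begin{equation}\label{Eqn:Duhamel}
u(t,\cdot)=P_\tau f+R,\qquad R=-\int_0^\tau P_r\big([L,\varphi]\,u(t-r,\cdot)\big)\,dr.
\end{equation}
The first order operator $[L,\varphi]$ has coefficients supported in $O_3\setminus O_2$. Moving it onto the kernel and using \eqref{Eqn:KSKernel}, we find $\eps\in(0,1)$ such that
\begin{equation}\label{Eqn:Remainder}
\|R\|_{C^N(O_1)}\leq Ce^{-\eps/\tau}\sup_{t/2\leq r\leq t}\|u(r,\cdot)\|_{L^1(O_3)}.
\end{equation}
Now choose $\tau=\min(t/2,\eps/H)$. Then $\|R\|_{C^N(O_1)}\leq Ce^{-H}$, and in particular $P_\tau f\leq u(t,\cdot)+Ce^{-H}$ on $O_1$. Also $\tau\leq1/H$ and $\sqrt{H/\tau}\leq C\Lambda$. Since $0\leq f\leq1$, Lemma \ref{Lem:Periodic} at time $\tau$ gives
\[
|X_{I_1}\cdots X_{I_j}u(t,x)|\leq C\,\Lambda_{|I_1|}^{|I_1|}\cdots\Lambda_{|I_j|}^{|I_j|}\left(u(t,x)+e^{-H}\right)
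\]
for $x\in O_1$, $j\leq N$, and words of weight at most $s$. Expanding each $Z_j$ in brackets and using the monotonicity in \eqref{Eqn:Scales}, we obtain \eqref{Eqn:Linear}.

With $H=\log(e/u(t,x))$, this bounds the second term of \eqref{Eqn:Log}. The first term is a linear combination, over partitions $\pi$ of $\{1,\dots,N\}$, of the products $\prod_{S\in\pi}(Z_Su/u)$, where $Z_S$ is the ordered product of the $Z_j$ with $j\in S$. So it obeys the same bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Kernel}]
The adjoint of $L$ is $L^*=\frac12\sum X_i^2+X_0'+c'$, with $X_0'=-X_0+\sum_{i\geq1}(\diver X_i)X_i$ and $c'$ smooth. Bracketing with $X_0'$ raises the weight by at most $2$, and the same is true with the roles of $X_0$ and $X_0'$ exchanged. So $L$ and $L^*$ define the same weights, and Theorem \ref{THM:Main} applies to both. No bound on $c'$ is required.

Taking $\tau=t/2$ in \eqref{Eqn:Duhamel} and \eqref{Eqn:Remainder}, and bounding $P_\tau f$ by \eqref{Eqn:KSKernel}, we see that every non-negative solution satisfies
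\[
\sup_Ku(t,\cdot)\leq Ct^{-\nu}\sup_{t/2\leq r\leq t}\|u(r,\cdot)\|_{L^1(U)}.
\]
We apply this to $L^*$ and $p_t(x,\cdot)$, whose mass is bounded for $t\leq 1$. It follows that $p_r\leq C_3t^{-\nu}$ on a neighborhood of $K\times K$ for $r\in[t/2,t]$. Now apply Theorem \ref{THM:Main}, in either variable, to $u=t^\nu p/C_3$. Then $\log(e/u)\leq CH$ for the stated $H$, which proves the first claim. If $p_t(x,y)\geq e^{-A/t}$, then $H\leq C/t$, so $\Lambda_s\leq C/t$ and $\Lambda_1\leq Ct^{-h_s}$. This gives \eqref{Eqn:Rates}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Riem}]
Locally, $L$ and $L^*$ are H\"ormander operators of step $1$. On compact sets and for $t\leq1$,
\[
C^{-1}t^{-n/2}e^{-Cd(x,y)^2/t}\leq p_t(x,y)\leq Ct^{-n/2},\qquad n=\dim M.
\]
These classical bounds use only local parabolic theory \cite{Aronson}. The upper bound is the mean value inequality for $p_t(x,\cdot)$ at scale $\sqrt t$. The lower bound follows by applying the Harnack inequality $C(1+d^2/t)$ times, along a path of length at most $Cd(x,y)$ in a fixed larger compact set.

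So Theorem \ref{THM:Main} applies to a small multiple of $t^{n/2}p$, with $H\leq C(1+d^2/t)$. Since $d$ is bounded, $H\leq C/t$, and hence $\Lambda\leq C\sqrt{H/t}\leq C(d/t+1/\sqrt t)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Harnack}]
We apply Theorem \ref{THM:Main} on a compact neighborhood of $K$. For (i), keep $H=\log(e/u(t,x))$ fixed. By \eqref{Eqn:Linear}, $|\nabla\log(u+e^{-H})|\leq C\Lambda^s$ on that neighborhood. We integrate from $x$ to $x'$ and use $e^{-H}=u(t,x)/e$.

For (ii), let $g=(\log(e/u(t,\cdot)))^{1-s}$, with $g=0$ where $u$ vanishes. This function is continuous, takes values in $[0,1]$, and by \eqref{Eqn:Log} satisfies $|\nabla g|\leq Ct^{-s/2}$ where it is positive. Hence $g(x)\leq Ct^{-s/2}d(x,x')$, which is the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Bridge}]
We first recall the construction of the bridge. Let $O$ be a relatively compact neighborhood of $y$. By the strong Markov property at the hitting time of $\partial O$, for $y'\in O$ the supremum of $p_{r'}(z,y')$ over $z\notin O$ and $r'\leq r$ equals the supremum over $z\in\partial O$ and $r'\leq r$. It is therefore finite, locally uniformly in $y'$, and tends to $0$ with $r$. In particular the Chapman--Kolmogorov equation holds pointwise, and
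\[
\mathcal M_t=p_{T-t}(\xi_t,y)/p_T(x,y),\qquad t<T,
\]
is a martingale for the diffusion $\xi$ started at $x$ (with $\mathcal M_t=0$ after explosion). The law $\Q$ of the bridge has density $\mathcal M_t$ up to each time $t<T$. For any stopping time $\sigma$,
\[
\Q(\sigma<T)=\E[\mathcal M_\sigma\,;\,\sigma<T].
\]
Taking $\sigma$ to be the first time after $T-r$ at which $\xi$ is outside $O$ shows that $\xi_t\to y$, $\Q$-almost surely. Taking $\sigma$ to be the first time at which $\mathcal M\leq\eps$ shows that $\Q(\inf_{t<T}\mathcal M_t<\eps)\leq\eps$.

Thus, almost surely, $p_{T-t}(\xi_t,y)$ is bounded below and $\xi_t$ is eventually close to $y$. The proof of Corollary \ref{Cor:Kernel} uses the step only near $K$, so it applies near $y$, with $H=O(\log\frac1{T-t})$. This gives the stated rate. By Girsanov's theorem, for smooth $f$,
\[
f(\xi_t)-\int_0^t\Big(Lf+\sum_{i=1}^mX_if\cdot X_i\log p_{T-r}(\cdot,y)\Big)(\xi_r)\,dr
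\]
is a $\Q$-local martingale on $[0,T)$, with quadratic variation $\int_0^t\sum_{i\geq 1}(X_if)^2(\xi_r)\,dr$. The path is relatively compact, so this local martingale extends to $[0,T]$. By the rate just proved, the drift has finite variation on $[0,T]$.
\end{proof}

\section{Sharpness of the exponents}\label{Sect:Sharp}

Let $V(x)=x_1^2\cdots x_m^2$. The fields $(\partial^\alpha V)\partial_z$ with $\alpha\neq0$ are brackets of weight $|\alpha|+2$, up to sign, so the operator in Theorem \ref{THM:Sharp} has step $s=2m+2$. Its $z$-coordinate can only increase, and this lets us build bounded solutions from the ground state of a Schr\"odinger operator.

For each $R$, the measure of the part of $\{V\leq R\}$ in a unit ball tends to $0$ as the ball goes to infinity. By the Sobolev inequality on unit balls and Rellich's theorem, $-\frac12\Delta+V$ has discrete spectrum on $L^2(\bR^m)$. (For $m=2$ this is Simon's example \cite{Simon}.) Let $\psi>0$ be its ground state, with eigenvalue $E>0$. Since $\psi\leq e^Ee^{\Delta/2}\psi$, it is bounded, and we normalize it so that $\psi\leq1$. We estimate $\psi$ from below by Harnack chains at the local scale of the potential, in the manner of \cite{Shen}.

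\begin{lemma}\label{Lem:Ground}
There are $C,\eps>0$ such that, for all large $H$, some $x^*\in\bR^m$ satisfies
\[
|x^*|\leq CH,\qquad\psi(x^*)\geq e^{-CH},\qquad|\nabla\log\psi(x^*)|\geq\eps H^{h_{m+1}-1}.
\]
\end{lemma}

\begin{proof}
Let $r_0=1$, and for $1\leq j\leq m$ put $r_j=r_{j-1}H^{-1/(m+2-j)}$ and $b_j=Hr_j$. Then $r_m=H^{1-h_{m+1}}$. Since $b_jr_j^{m+1-j}=r_{j-1}^{m+2-j}$, induction gives
\begin{equation}\label{Eqn:Product}
b_1\cdots b_j\,r_j^{m+1-j}=1.
\end{equation}
Join $0$ to $b=(b_1,\dots,b_m)$ by $m$ segments, the $j$th of which moves $x_j$ from $0$ to $b_j$. Within distance $2r_j$ of the $j$th segment, we have $|x_i|\leq3b_i$ for $i\leq j$ and $|x_i|\leq2r_j$ for $i>j$. By \eqref{Eqn:Product}, $r_j^2|V-E|\leq9^m+E$ there. By the elliptic Harnack inequality, $\psi$ varies by a bounded factor on each ball of radius $r_j$ centered on this segment. The segment has length $Hr_j$, so $\psi\geq e^{-CH}$ on the closed ball $O$ of radius $r_m$ about $b$.

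For $H\geq2$ we have $x_i\geq b_i/2$ on $O$, so $V\geq4^{-m}r_m^{-2}$ there, by \eqref{Eqn:Product} with $j=m$. For large $H$ it follows that
\[
\Delta\log\psi+|\nabla\log\psi|^2=2(V-E)\geq4^{-m}r_m^{-2}\quad\text{on }O.
\]
Let $g$ be the maximum of $|\nabla\log\psi|$ on $O$, attained at $x^*$. Averaging over $O$ and using the divergence theorem gives $mg/r_m+g^2\geq4^{-m}r_m^{-2}$. Hence $g\geq\eps/r_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:Sharp}]
Let $\lambda=\sqrt{H/t}$, so that $\lambda\geq H$. Put
\[
f(x,z)=\one_{\{z\geq0\}}\,e^{-\lambda^sz}\psi(\lambda x),\qquad u(r,\cdot)=P_rf.
\]
Then $u$ is a smooth solution for $r>0$, with $0\leq u\leq1$. The diffusion from $(x,z)$ is $(x+B_r,\,z+\int_0^rV(x+B_{r'})\,dr')$, so it never leaves $\{z\geq0\}$. By homogeneity, $\psi(\lambda\,\cdot)$ is an eigenfunction of $-\frac12\Delta+\lambda^sV$ with eigenvalue $E\lambda^2$. The Feynman--Kac formula therefore gives
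\[
u(t,x,z)=e^{-EH}e^{-\lambda^sz}\psi(\lambda x)\qquad\text{for }z\geq0.
\]
Take $q=(x^*/\lambda,\lambda^{-s})$, with $x^*$ from Lemma \ref{Lem:Ground}. This point lies in a fixed compact set, and (i) follows for $A$ large enough.

For (ii), take $H=1/t$, and let $D$ be either $\partial_z^N$ or the $\partial_{x_i}$ attaining the maximum in (i). Then $|Du|\geq\kappa u$ at $(t,q)$, where $\kappa=t^{-sN}$ or $\kappa=\eps t^{-h_{s/2}}$ respectively. By the Gaussian tail of $\sup_{r\leq t}|B_r|$, there is a fixed compact set $K'$ that contains the diffusion from $q$ at time $t$, except with probability $Ce^{-2A/t}$. Let
\[
\Omega=\{q'\in K':p_t(q,q')\geq e^{-2A/t}\},\qquad v(r,\cdot)=P_r(f\one_{\Omega^c}).
\]
Then $0\leq v\leq1$ and $v(t,q)\leq Ce^{-2A/t}$. By \eqref{Eqn:Linear} with parameter $2A/t$, we have $|Dv(t,q)|\leq Ct^{-C}e^{-2A/t}$. For small $t$ this is at most $\frac\kappa2u(t,q)$, and so
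\[
\int_\Omega|Dp_t(q,q')|\,f(q')\,dq'\geq\frac\kappa2u(t,q)\geq\frac\kappa2\int_\Omega p_t(q,q')\,f(q')\,dq'.
\]
Since $u(t,q)>0$, some $q'\in\Omega$ satisfies $|Dp_t(q,q')|\geq\frac\kappa2p_t(q,q')$. This proves (ii), after enlarging $A$ and $K$ and halving $\eps$.
\end{proof}

\section{The stationary case and remaining questions}\label{Sect:Remarks}

Theorem \ref{THM:Main} also covers solutions of $Lu=0$ under H\"ormander's original condition, in which $X_0$ itself may be needed to span. Suppose that $X_0$ and the $X_I$ with $|I|\leq s$ span every tangent space. The operator $\frac12\partial_z^2+e^{2z}L$ on $M\times\bR$ has step $s'=\max(s,3)$, because $[e^{2z}X_0,\partial_z]=-2e^{2z}X_0$, and $u$ is a stationary solution for it. Hence, if $0<u\leq1$, then
\[
|\nabla^N\log u|\leq C\left(\log\frac eu\right)^{s'N}
\]
on compact sets. This applies, for example, to invariant densities.

Our sharpness statements concern the class of all operators of a given step, and particular operators can do better. For symmetric sub-Laplacians, the horizontal gradient bound of \cite{BY} is stronger than \eqref{Eqn:Log} by the factor $H^{h_s-1}$. For Kolmogorov operators with linear drift and constant noise, the explicit Gaussian kernel also has no such loss. It would be interesting to characterize the operators for which the rate $1/t$ survives.

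Finally, let $\gamma_s$ be the infimum of the exponents that can replace $h_s$ in \eqref{Eqn:Rates}, with $N=1$, for all operators of step $s$. For $s\geq4$ we have shown that
\[
h_{\lfloor s/2\rfloor}\leq\gamma_s\leq h_s,
\]
so that $\gamma_s=\log s+O(1)$. We have not determined $\gamma_s$ exactly, nor the best exponent for unrestricted derivatives when $s\geq3$ is odd. The gap arises because our proof passes through every weight, whereas the example, being built from a non-negative polynomial, uses only the even ones.

\begin{thebibliography}{99}

\bibitem{Aronson} D. G. Aronson, \emph{Non-negative solutions of linear parabolic equations}, Ann. Scuola Norm. Sup. Pisa \textbf{22} (1968).

\bibitem{BallyRey} V. Bally and C. Rey, \emph{Approximation of Markov semigroups in total variation distance}, Electron. J. Probab. \textbf{21} (2016).

\bibitem{BY} F. Baudoin and G. Yang, \emph{Li--Yau inequalities on Dirichlet spaces}, arXiv:2612.09973.

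\bibitem{BAL} G. Ben Arous and R. L\'eandre, \emph{D\'ecroissance exponentielle du noyau de la chaleur sur la diagonale II}, Probab. Theory Related Fields \textbf{90} (1991).

\bibitem{CaoYau} H.-D. Cao and S.-T. Yau, \emph{Gradient estimates, Harnack inequalities and estimates for heat kernels of the sum of squares of vector fields}, Math. Z. \textbf{211} (1992).

\bibitem{CLW} X. Chen, X.-M. Li, and B. Wu, \emph{Logarithmic heat kernel estimates without curvature restrictions}, Ann. Probab. \textbf{51} (2023).

\bibitem{CMP} C. Cinti, S. Menozzi, and S. Polidoro, \emph{Two-sided bounds for degenerate processes with densities supported in subsets of $\bR^N$}, arXiv:1203.4918.

\bibitem{GW} A. Guillin and F.-Y. Wang, \emph{Degenerate Fokker--Planck equations: Bismut formula, gradient estimate and Harnack inequality}, J. Differential Equations \textbf{253} (2012).

\bibitem{Hamilton} R. S. Hamilton, \emph{A matrix Harnack estimate for the heat equation}, Comm. Anal. Geom. \textbf{1} (1993).

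\bibitem{Hormander} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. \textbf{119} (1967).

\bibitem{Hsu} E. P. Hsu, \emph{Estimates of derivatives of the heat kernel on a compact Riemannian manifold}, Proc. Amer. Math. Soc. \textbf{127} (1999).

\bibitem{Kunita} H. Kunita, \emph{Stochastic flows and stochastic differential equations}, Cambridge University Press, 1990.

\bibitem{Kusuoka} S. Kusuoka, \emph{Malliavin calculus revisited}, J. Math. Sci. Univ. Tokyo \textbf{10} (2003).

\bibitem{KS2} S. Kusuoka and D. Stroock, \emph{Applications of the Malliavin calculus II}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{32} (1985).

\bibitem{KS3} S. Kusuoka and D. Stroock, \emph{Applications of the Malliavin calculus III}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{34} (1987).

\bibitem{Li} X.-M. Li, \emph{On hypoelliptic bridge}, Electron. Commun. Probab. \textbf{21} (2016).

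\bibitem{NS} R. W. Neel and L. Sacchelli, \emph{Localized bounds on log-derivatives of the heat kernel on incomplete Riemannian manifolds}, arXiv:2212.09559.

\bibitem{NS2} R. W. Neel and L. Sacchelli, \emph{Uniform, localized asymptotics for sub-Riemannian heat kernels, their logarithmic derivatives, and associated diffusion bridges}, arXiv:2012.12888.

\bibitem{Rey} C. Rey, \emph{H\"ormander properties of discrete-time Markov processes}, arXiv:2401.01167.

\bibitem{Shen} Z. Shen, \emph{On fundamental solutions of generalized Schr\"odinger operators}, J. Funct. Anal. \textbf{167} (1999).

\bibitem{Sheu} S.-J. Sheu, \emph{Some estimates of the transition density of a nondegenerate diffusion Markov process}, Ann. Probab. \textbf{19} (1991).

\bibitem{Simon} B. Simon, \emph{Some quantum operators with discrete spectrum but classically continuous spectrum}, Ann. Physics \textbf{146} (1983).

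\bibitem{SZ} P. Souplet and Q. S. Zhang, \emph{Sharp gradient estimate and Yau's Liouville theorem for the heat equation on noncompact manifolds}, Bull. London Math. Soc. \textbf{38} (2006).

\bibitem{Bridges} \emph{Stochastic differential equations for conditioned diffusions and diffusion bridges: weak solutions in time-varying domains}, preprint, arXiv:2612.31794.

\bibitem{ST} D. W. Stroock and J. Turetsky, \emph{Upper bounds on derivatives of the logarithm of the heat kernel}, Comm. Anal. Geom. \textbf{6} (1998).

\bibitem{WZ} F.-Y. Wang and X.-C. Zhang, \emph{Derivative formula and applications for degenerate diffusion semigroups}, J. Math. Pures Appl. \textbf{99} (2013).

\end{thebibliography}

\end{document}
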